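# The diffusive epidemic process with unequal jump rates: extinction and survival

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kesten and Sidoravicius proved that an infection with recovery among Poisson random walks has an extinction phase and a survival phase, provided healthy and infected particles jump at the same rate. We remove this assumption. For any two positive jump rates and in every dimension, the infection dies out if recovery is fast, the density is low, or transmission is slow. For $d\ge2$ it survives if recovery is slow or the density is high. The main new tool is a local mixing estimate that remains valid when the infection changes the motion.

## 1. Introduction

### The model

Place independent Poisson$(\mu)$ numbers of particles on the sites of $\mathbb Z^d$, and one more particle at the origin. Each particle is healthy or infected. A healthy particle jumps to each neighbouring site at rate $1$, and an infected one at rate $D\in(0,\infty)$. Up to a time change this covers any two positive rates. Infected particles become healthy at rate $\lambda\in(0,\infty)$. We treat three transmission rules.

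- **(J)** An infected particle that jumps to a site infects all particles there. A healthy particle that jumps onto an infected one becomes infected. This is the rule of [KS06].
- **(R)** Each infected particle infects each healthy particle on its site at rate $\beta\in(0,\infty)$. This is the *diffusive epidemic process* of statistical physics [KSS, WOH].
- **(I)** Infection is instantaneous on contact. That is, (J) applies, only a lone particle can recover, and no site initially holds both types.

### Previous results

Physicists predict a phase transition for every $D$, with different critical behaviour for $D<1$, $D=1$ and $D>1$; see [DRS]. The rigorous results are as follows.

- For $D=1$ and rule (J), Kesten and Sidoravicius [KS06] proved survival for small $\lambda$ and extinction for large $\lambda$, confirming a conjecture they learned from Meester. They give two reasons for assuming equal rates: the trajectories can then be sampled in advance, and monotonicity may fail otherwise.
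- Baldasso and Stauffer [BS] proved survival results for rule (I) with $D=1$. Baldasso, Hilário and Ornelas [BHO] proved both phases on the zero-range process, and Gracar [G] did so for Brownian particles. In all these works the infection does not affect the motion.
- If healthy particles do not move, rule (I) gives activated random walks. Their absorbing phase was established using an abelian property [RS, ST], which is not available here.
- For unequal positive rates and *no recovery*, linear growth was proved by Kesten and Sidoravicius [KS05] (upper bound) and by Dauvergne and Sly [DS1] (lower bound).

To my knowledge, neither phase had been established for any $D\neq1$ with $\lambda>0$.

### New results

In each statement, the parameters not mentioned are arbitrary and fixed.

**Theorem 1 (extinction).** *Let $d\ge1$ and $D\in(0,\infty)$. Assume one of the following:*

*(a) the rule is (J) or (R), and $\lambda$ is sufficiently large;*

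*(b) the rule is (J), (R) or (I), and $\mu$ is sufficiently small;*

*(c) the rule is (R), and $\beta$ is sufficiently small.*

*Then there are $c,C>0$ such that, whichever particles are infected initially,*
$$\mathbb P(\text{an infected particle is at the origin at some time}\ge t)\le Ce^{-t^c}.$$
*If the initially infected particles lie in a fixed finite set, then also*
$$\mathbb P(\text{some particle is infected at time }t)\le Ce^{-t^c},$$
*with $C$ depending on that set.*

**Theorem 2 (survival).** *Let $d\ge2$ and $D\in(0,\infty)$, take any of the three rules, and start the infection at the origin. The probability that infected particles exist at all times tends to $1$ as $\lambda\to0$, and also as $\mu\to\infty$.*

Thus for $d\ge2$ both phases occur at every pair of positive jump rates. We do not prove that a single critical value separates them. Local survival, and survival for $d=1$, also remain open when $D\ne1$.

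### Method

We follow the strategy of [G], whose extinction scheme comes from [BHO]. Its key step is local mixing (see also [PSSS]): a density bound on a coarse scale yields, after a while, a slightly weaker bound on a finer scale. These losses are summable, and the renormalisation is started by the fact that small isolated groups of particles recover.

In [G], mixing comes from the independence of the trajectories. When $D\ne1$, changes of speed can concentrate particles, so we prove mixing and extinction together. The density $\rho$ and the jump activity $j$ satisfy $\partial_t\rho\approx\Delta j$, and $j=\rho$ wherever there is no infection. Extinction at one scale then gives a maximum principle for $\Delta^{-1}\rho$. The maximum principle gives mixing at a larger scale, and mixing gives extinction there. The flatness argument in Lemma 5.5 is in the spirit of Savin [Sa].

For survival we use the cascade of bad events, the auxiliary paths and the sampling argument of [G]; the auxiliary paths originate in [BS]. The slowly expanding envelope of the infected set comes from [DS1, DS2], which build on [SS]. A short variational argument replaces their encapsulation theorem.

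## 2. Construction and conventions

Give each particle independent Poisson clocks: healthy jump clocks and infected jump clocks (one of each per direction), and a recovery clock. Under (R), add infection clocks of rate $\beta$ numbered $1,2,\dots$. Clock $k$ infects the particle if at least $k$ infected particles share its site. Let $\mathcal F_t$ be generated by the initial state and the clocks up to time $t$.

These clocks determine the process. Up to time $T$, a particle stays in the ball around its starting point whose radius $N$ is the number of rings of its jump clocks. Each site lies in finitely many such balls. For a short interval $I\subset[0,T]$, the balls of particles with a jump ring in $I$ form a subcritical Boolean model, because $\mathbb E[(N+1)^{2d};\text{ring in }I]$ is small. So during $I$ the dynamics splits into finite systems.

The remaining conventions apply to Sections 3–6.

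**Scaling.** Multiply space by $h\in(0,1]$ and time by $h^2$. Particle $i$ then has position $X_i\in h\mathbb Z^d$ and generator $a_i\Delta_h$, where $a_i\in\{1,D\}$ and
$$\Delta_hf(x)=h^{-2}\sum_{e\in\mathbb Z^d,\,|e|=1}\big(f(x+he)-f(x)\big).$$
The density per unit volume is $\mu_0=\mu h^{-d}$. In cases (a) and (c) take $h=1$. In case (b) take $h=\mu^{1/d}$, so that $\mu_0=1$. Unless stated otherwise, **constants, and the meaning of "large", depend only on $d,D,\mu_0$.** Put $a_-=\min(1,D)$ and $a_+=\max(1,D)$.

**Notation.** Balls $B_R(x)$ are closed and Euclidean. Let $Q_R(x,t)=B_R(x)\times[t-R^2,t]$ and $Q_R=Q_R(0,0)$. A set is *clean* if it contains no infected particle.

A set of outcomes is *$\delta$-rare on $[s,t]$* if it is contained in some $E\in\mathcal F_t$ with $\mathbb P(E\mid\mathcal F_s)\le\delta$. We only consider intervals with $s\ge0$. These bounds add under unions. They multiply under intersections when the intervals have disjoint interiors.

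**Fields.** Fix a smooth radial probability density $g$, supported in $B_1(0)$ and positive on $B_{1/2}(0)$. Let $g_R=R^{-d}g(\cdot/R)$ and
$$\rho_R(x,t)=\mu_0^{-1}\sum_i g_R(x-X_i(t)),\qquad j_R(x,t)=\mu_0^{-1}\sum_i a_i(t)\,g_R(x-X_i(t)).$$
Then $j_R=a\rho_R$ for a measurable function $a$ with values in $[a_-,a_+]$. Also $j_R=\rho_R$ at $x$ when $B_R(x)$ is clean.

By Newton's theorem there is a function $K_R$ supported in $B_R(0)$ with
$$\Delta K_R=g_R-\delta_0,\qquad \|K_R\|_1\le CR^2,\qquad\|\nabla K_R\|_1\le CR.$$

**Krylov–Safonov estimates.** Call $w$ *regular* if $w,\nabla w,\nabla^2w$ are continuous and $w$ is piecewise $C^1$ in $t$. Conditions involving $\partial_tw$ are required only outside finitely many times.

We use the following standard result ([KrS]; [Li, Chapter VII]). There is $\alpha=\alpha(d,D)\in(0,1)$ such that, if $w$ is regular on $Q_1$ and $|\partial_tw-a\Delta w|\le H$ with $a$ measurable and $a_-\le a\le a_+$, then
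$$\|w\|_{C^\alpha(Q_{3/4})}\le C\big(\|w\|_{L^1(Q_1)}+H\big).\tag{1}$$
The norm includes the supremum and uses the parabolic distance. If also $w\ge0$, then for each $\tau>0$,
$$\sup_{Q_{3/4}\cap\{t\le-\tau\}}w\le C_\tau\big(w(0,0)+H\big).\tag{2}$$

**Parameters.** Set $A=24(2d+4)/\alpha$, $b=3d+5$, and
$$r(S)=2+\frac1{\log S},\qquad \epsilon(S)=(\log S)^{-A},\qquad S'=S^{1-\theta},\qquad S''=(S')'.$$
Here $\theta=\theta(d,D)>0$ satisfies $\theta\le 1/(100(d+4))$, $A\theta\le1/2$, and condition (11) below.

A space-time region is *$R$-thin* if $\rho_R\le r(R)$ on it. Every ball of radius $R/2$ centred in such a region holds at most $CR^d$ particles.

## 3. Martingale estimates

**Lemma 3.1 (conservation law).** *Let $L$ be large, $L^{1-3\theta}\le m\le L$, and let $I$ be a time interval of length at most $L^2$. Outside a set that is $e^{-L^{1/3}}$-rare on $I$,*
$$\Big|\rho_m(y,t)-\rho_m(y,s)-\int_s^t\Delta j_m(y,u)\,du\Big|\le L^{-1/4}$$
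*whenever $y\in B_L(x)$, $[s,t]\subset I$, and $B_{3m}(y)$ holds at most $n=L^{d+\theta}$ particles throughout $[s,t]$.*

*Proof.* For $k\le4$ we have $nm^{-d-k}\le L^{-k+0.04}$. Hence replacing $y$ by a nearest point $y_0\in\mathbb Z^d$, and $\Delta$ by $\Delta_h$, changes the expression by $O(L^{-0.9})$. The result is an increment of a martingale.

Integrate against this martingale the predictable indicator that $B_{2m}(y_0)$ holds at most $n$ particles. This leaves the relevant increments unchanged. The new martingale has jumps at most $Cm^{-d-1}\le L^{-1}$, and predictable quadratic variation at most $CL^2nm^{-2d-2}\le L^{-0.9}$ over $I$. By Bernstein's inequality for martingales, it moves by more than $L^{-1/4}/4$ with conditional probability at most $2e^{-cL^{0.4}}$. Sum over $y_0$. ∎

When this estimate holds on a cylinder with bottom time $s$, we put $\tilde\rho_m(\cdot,t)=\rho_m(\cdot,s)+\int_s^t\Delta j_m$. Then
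$$\partial_t\tilde\rho_m=\Delta j_m,\qquad|\tilde\rho_m-\rho_m|\le L^{-1/4}.\tag{3}$$

**Lemma 3.2 (isolation).** *Let $\ell\ge1$, $n\in\mathbb N$, $\tau>0$, and let $\sigma$ be a bounded stopping time. Let $\zeta$ be the first time $\ge\sigma$ at which $B_{\ell+2}(x)$ holds more than $n$ particles. On $\{\zeta>\sigma\}$ there is an $\mathcal F_\sigma$-measurable set of "inner" particles, all in $B_{\ell+1}(x)$ at time $\sigma$, with the following property. With conditional probability at least $1-Cn^3\tau$, no other particle lies in $B_\ell(x)$ or meets an inner particle during $[\sigma,\sigma+\tau]\cap[\sigma,\zeta)$.*

*Proof.* Take a smooth $f$ with values in $[0,1]$, equal to $1$ on $B_\ell(x)$ and to $0$ outside $B_{\ell+1}(x)$, whose first two derivatives are bounded by $C$. At most $n$ of the values $f(X_i(\sigma))$ are positive. So some open interval of length $1/(n+1)$ in $(0,1)$ contains none of them. Call a particle inner if its value lies above this interval.

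It suffices that every $f(X_i)$ moves by less than $1/(2n+2)$. Each drift is at most $C\tau$, which is less than $1/(4n+4)$ unless the claim is trivial. The predictable quadratic variations up to $(\sigma+\tau)\wedge\zeta$ sum to at most $Cn\tau$. Apply Doob's inequality and sum over $i$. ∎

**Lemma 3.3 (speed).** *Let $R$ be large and $s\le t\le s+R^3$. The following event is $e^{-R/10}$-rare on $[s,t]$: the region $B_{R^b}(x)\times[s,t]$ is $R$-thin, $B_{R^b/2}(x)$ is clean at time $s$, and $B_R(x)$ is not clean at some time in $[s,t]$.*

*Proof.* Thinness bounds the number of particles in $B_{3R}(y)$, for $y\in B_{R^b/2}(x)$, by an integer $n\le CR^d$. Choose $\tau=cn^{-3}$ so that the error in Lemma 3.2 is at most $1/2$.

Suppose $B_{2R}(y)$ is clean at time $u$. Put $\sigma_0=u$, and for $k\ge1$ let $\sigma_k$ be the first later time at which $B_{2R-2k}(y)$ is not clean. Jumps have length at most $1$, so $B_{2R-2k-1}(y)$ is clean at time $\sigma_k$. Let $E_k$ be the event that $\sigma_k\le u+\tau$ and that $B_{3R}(y)$ holds at most $n$ particles throughout $[u,\sigma_k]$. Lemma 3.2 gives $\mathbb P(E_{k+1}\mid\mathcal F_{\sigma_k})\le1/2$ on $E_k$. So the probability that the infection reaches $B_R(y)$ by time $u+\tau$, with the particle bound still in force, is at most $2^{-\lfloor R/2\rfloor}$.

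Take a union bound over $y\in\mathbb Z^d\cap B_{R^b/2}(x)$ and over the $O(R^{3d+3})$ time steps of length $\tau$. Outside the exceptional event, the clean ball around $x$ loses at most $2R$ in radius per step. The total loss is $O(R^{3d+4})<R^b/4$. ∎

## 4. Contacts

Put $H=6a_+$.

**Lemma 4.1.** *There is $C_*$ with the following property. Let $W\ge0$ be regular on $Q_\ell(z)$, with $W(z)=0$ and $|\partial_tW-a\Delta W|\le H$. If $S\le\ell$ and $(S/\ell)^8\sup W\le\ell^2$, then $W\le C_*S^2$ on $Q_S(z)$.*

*Proof.* Let $M(s)=\sup_{Q_s(z)}W$. For $(y,t)\in Q_{s/2}(z)$ and small $\tau$, (1) and (2) give
$$W(y,t)\le W(y,t-\tau s^2)+C\tau^{\alpha/2}(M(s)+s^2)\le C_\tau s^2+C\tau^{\alpha/2}M(s).$$
Fix $\tau$ with $C\tau^{\alpha/2}\le2^{-10}$. Iteration gives $M(S)/S^2\le C+C(S/\ell)^8M(\ell)/\ell^2$. ∎

**Lemma 4.2.** *Suppose that (3) holds on $Q_{3R}(x,t)$, and that $\int_{B_{3R}(x)}\rho_m\le CR^d$ at all its times. Then on $Q_R(x,t)$ the function $V=K_R*\tilde\rho_m$ is $O(R^2)$, and its spatial $\alpha$-Hölder seminorm is $O(R^{2-\alpha})$.*

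*Proof.* On $Q_{2R}(x,t)$ we have $\Delta V=g_R*\tilde\rho_m-\tilde\rho_m$ and $\partial_tV=g_R*j_m-j_m$. Writing $j_m=a\rho_m$, we get
$$\partial_tV-a\Delta V=g_R*j_m-a\,g_R*\tilde\rho_m+a(\tilde\rho_m-\rho_m)=O(1).$$
Also $\int_{B_{2R}(x)}|V|\le CR^{d+2}$ at each time. Rescale and apply (1). ∎

For a regular $w$ and a smoothing length $m$, define
$$p_w=\rho_m-\Delta w,\qquad q_w=j_m-\partial_tw.$$
Suppose $m\le R$ and $B_{2R}(y)$ holds at most $n$ particles. Convolving $\rho_m=p_w+\Delta w$ with $g_R$, and using $\|g_R-g_R*g_m\|_\infty\le CmR^{-d-1}$, gives
$$\rho_R(y)\le\sup_{B_R(y)}p_w+CR^{-2}\sup_{B_R(y)}|w|+CnmR^{-d-1}.\tag{4}$$
In every application, the last term is at most a negative power of $R$.

Call $w$ *$S$-admissible* if, with $m=S'$,
$$|p_w|\le r(S),\qquad|q_w|\le a_+r(S).$$
In that case $|\partial_tw-a\Delta w|=|ap_w-q_w|\le H$.

**Definition.** An *$S$-contact at $z$* consists of an $S$-admissible $w$ on $Q_S(z)$ and a sign $\omega\in\{\pm1\}$ such that $W=\omega w$ satisfies
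$$W(z)=0,\qquad0\le W\le C_*S^2,\qquad\omega(p_w-q_w)\ge\epsilon(S)\quad\text{on }Q_S(z).$$

At a contact,
$$\partial_tW-\Delta W\ge\epsilon(S)+\omega(j_m-\rho_m).\tag{5}$$
So contacts are impossible in the absence of infection. They record local failures of the maximum principle for the heat equation.

If there is a contact at $(x,t)$, then testing $\rho_m=p_w+\Delta w$ against a smooth cutoff shows that
$$B_{0.8S}(x)\text{ holds at most }CS^d\text{ particles throughout }[t-S^2,t].\tag{6}$$

**Lemma 4.3.** *Consider an $S$-contact at $z$, with $S$ large, and let $Q_s(x_1,t_1)\subset Q_{S/2}(z)$. Suppose that $B_{s+S'}(x_1)$ is clean during $[t_1-s^2,t_1]$, except for a set of times of measure at most $S^{-d}$. Then*
$$W\ge\frac{\epsilon(S)s^2}{8d+4}-C\quad\text{on }Q_{s/2}(x_1,t_1).$$

*Proof.* Let $e(t)=\sup_{B_s(x_1)}|j_m-\rho_m|$. By (6), its integral over $[t_1-s^2,t_1]$ is at most $C$. By (5), the nonnegative function $\widetilde W=W+\int_{t_1-s^2}^te$ satisfies $(\partial_t-\Delta)\widetilde W\ge\epsilon(S)$. For $(y_0,t_0)\in Q_{s/2}(x_1,t_1)$, compare $\widetilde W$ on $Q_{s/2}(y_0,t_0)$ with
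$$\frac{\epsilon(S)}{2d+1}\Big(\frac{s^2}4-|y-y_0|^2-(t_0-t)\Big).\qquad∎$$

## 5. The induction

We prove two statements together, for all $z=(x,t)$.

- $(\mathrm C_S)$: The existence of an $S$-contact at some point of $Q_1(z)$ is $S^{-2d-8}$-rare on $[t-2S^2,t]$.
- $(\mathrm E_S)$: The event that $B_{S^b}(x)\times[t-S^3,t]$ is $S$-thin and $B_S(x)$ is not clean at time $t$ is $e^{-S^{1/4}}$-rare on $[t-S^3,t]$.

**Lemma 5.1 (maximum principle).** *Let $L$ be large, put $S=L'$, and assume $(\mathrm C_S)$. Fix $x_0$ and an interval $I$ of length at most $4L^2$. Outside a set that is $e^{-L^{\theta/2}}$-rare on $I$, the following holds.*

*Let $Z=B_L(x)\times[t_0,t_1]\subset B_{2L}(x_0)\times I$. Let $w$ be $S$-admissible on $Z$ with $|w|\le L^{2+\theta}$, and let $\omega=\pm1$. Suppose that*

- *$\omega w\ge0$ when $t=t_0$ and when $|y-x|\ge L/2$;*
- *$\omega(p_w-q_w)\ge\epsilon(S)$ wherever $\omega w<0$.*

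*Then $\omega w\ge-CL^{2-\theta}$ on $Z$.*

*Proof.* Cut $I$ into slots of length $S^2$, and discard the first two and any incomplete last one. Call a remaining slot bad if there is an $S$-contact in $B_{2L}(x_0)$ at one of its times. By $(\mathrm C_S)$, this is $L^{-1}$-rare on the union of that slot and the two before it.

There are at most $4L^{2\theta}$ slots. Splitting them by index modulo $3$, the conditional probability that more than $L^\theta$ are bad is at most $3(4L^{2\theta-1})^{L^\theta/3}$. Exclude this event.

Put $\ell=L^{1-\theta/2}$. Let $\mathcal B$ be the union of $[t_0,t_0+\ell^2]$ with the bad and discarded slots. Then $|\mathcal B|\le CL^{2-\theta}$.

Let $W=\omega w$, and let $f(t)$ be its minimum over $B_L(x)\times[t_0,t]$. This function is Lipschitz and nonincreasing, with $f(t_0)\ge0$. Consider a time $t$, outside a null set, at which $f'(t)<0$ and $f(t)\le-2C_*S^2$. The minimum is then attained at a point $(y,t)$ with $|y-x|<L/2$. There $\Delta W\ge0$, so
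$$f'(t)\ge\partial_tW(y,t)\ge-H.$$

We claim that $t\in\mathcal B$. If $t>t_0+\ell^2$, apply Lemma 4.1 to $W-f(t)$ on $Q_\ell(y,t)$. Its hypothesis holds because $2L^{2+\theta}L^{-4\theta}\le\ell^2$. It gives $W\le f(t)+C_*S^2<0$ on $Q_S(y,t)$. Hence $w-\omega f(t)$ gives an $S$-contact at $(y,t)$, which proves the claim.

Integrating $f'$ gives $f(t_1)\ge-2C_*S^2-H|\mathcal B|$. ∎

The next lemma replaces the local mixing theorem of [G].

**Lemma 5.2 (local mixing).** *Let $R$ be large, put $L=R\log^8R$, and assume $(\mathrm C_{L'})$. The event that $Q_{4L}(z)$ is $R$-thin but $Q_{R/2}(z)$ is not $(R/2)$-thin is $e^{-R^{\theta/3}}$-rare on $[t-16L^2,t]$.*

*Proof.* Translate so that $z=(0,0)$, and put $m=L''$. Assume $Q_{4L}$ is $R$-thin, and exclude the exceptional sets of Lemma 3.1 (at scale $4L$) and Lemma 5.1. Then (3) holds on $Q_{4L}$.

*Step 1: averaging.* Put $\nu=R^{-2}\log^{-6}R$ and
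$$Gf(\cdot,t)=\int_0^\infty\nu e^{-\nu s}e^{s\Delta}f(\cdot,t-s)\,ds,\qquad\text{so that}\qquad(\partial_t-\Delta)Gf=\nu(f-Gf).$$
If $f$ vanishes on $Q_{2L}$ and is bounded by a power of $L$, then $Gf$ is smaller than every power of $1/L$ on $Q_L$. Indeed, the relevant part of the kernel has mass at most $Ce^{-cL\sqrt\nu}$, and $L\sqrt\nu=\log^5R$. We call such terms negligible.

Take a smooth cutoff $0\le\chi\le1$ on $\{t\le0\}$, varying on scale $L$, equal to $1$ on $Q_{2L}$ and to $0$ outside $Q_{3L}$. Define
$$\bar\rho=G(\chi\tilde\rho_m),\qquad\bar\jmath=G(\chi j_m),\qquad u=(\bar\jmath-\bar\rho)/\nu.$$
By (3), $E=\partial_t\bar\rho-\Delta\bar\jmath$ is negligible. On $Q_L$, direct computation gives
$$\Delta u=\tilde\rho_m-\bar\rho-E/\nu,\qquad\partial_tu=j_m-\bar\jmath-E/\nu.$$
Therefore
$$p_u=\bar\rho+O(L^{-1/4}),\qquad q_u=\bar\jmath+O(L^{-1/4}),\qquad p_u-q_u=-\nu u+O(L^{-1/4}).\tag{7}$$

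*Step 2: bounds on the averages.* Write $\tilde\rho_m=g_R*\tilde\rho_m-\Delta V$ with $V=K_R*\tilde\rho_m$. Up to a negligible term,
$$\bar\rho=G(\chi\,g_R*\tilde\rho_m)-G\Delta(\chi V).$$
The first term is at most $r(R)+L^{-1/4}$, because $g_R*\rho_m=g_m*\rho_R$. By Lemma 4.2, $\chi V$ has spatial Hölder seminorm $O(R^{2-\alpha})$. Since $\|\Delta e^{s\Delta}f\|_\infty\le Cs^{\alpha/2-1}[f]_\alpha$, the second term is $O((\nu R^2)^{1-\alpha/2})$. So on $Q_L$,
$$-L^{-1/4}\le\bar\rho\le r(R)+C\log^{-3}R,\qquad0\le\bar\jmath\le a_+(\bar\rho+L^{-1/4}).\tag{8}$$
In particular $|u|\le C_1/\nu$ for a constant $C_1$.

*Step 3: $u$ is small.* For either sign $\omega$, let $w=u+\omega\psi$, where
$$\psi=R^2\log^{-3}R+4C_1(|y|^2-t)\log^{-10}R.$$
Since $r(L')-r(R)\ge c/\log R$, (7) and (8) show that $w$ is $L'$-admissible on $Q_L$. Since $\nu L^2=\log^{10}R$, we have $\omega w\ge0$ when $t=-L^2$ or $|y|\ge L/2$. Where $\omega w<0$ we have $-\omega u>\psi$, and so
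$$\omega(p_w-q_w)\ge\nu\psi-C\log^{-10}R\ge\tfrac12\log^{-9}R\ge\epsilon(L').$$
Lemma 5.1, applied with both signs, gives $|u|\le2R^2\log^{-3}R$ on $Q_R$.

Now (4), (7) and (8) give $\rho_{R/2}\le r(R)+C\log^{-3}R$ on $Q_{R/2}$. This is at most $r(R/2)$, because $r(R/2)-r(R)\ge\log2/\log^2R$. ∎

**Lemma 5.3 (local extinction).** *Let $R$ be large, and assume $(\mathrm C_s)$ and $(\mathrm E_s)$ for all $s\in[R^{1/(4b)},R^{1-\theta/2}]$. The event that $Q_{R\log^9R}(z)$ is $R$-thin and $B_R(x)$ is not clean at time $t$ is $e^{-R^c}$-rare on $[t-R^2\log^{18}R,t]$.*

*Proof.* Let $R_i=2^{-i}R$, and stop at the first $\ell=R_k\le R^{1/(2b)}$. Put $s_0=R\log^9R$ and $s_{i+1}=s_i-4R_i\log^8R_i$. Then $s_k\ge2R$.

Apply Lemma 5.2 at polynomially many points. Outside an exceptional set, if $Q_{s_i}(z)$ is $R_i$-thin, then $Q_{s_{i+1}}(z)$ is $R_{i+1}$-thin. Hence $Q_{2R}(z)$ is $\ell$-thin.

Now cover $B_R(x)$ by polynomially many balls of radius $\ell$ and apply $(\mathrm E_\ell)$. Every exceptional probability is stretched-exponentially small in $R$. ∎

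In the next two lemmas, assume that $S$ is large and that
$$(\mathrm C_s)\text{ and }(\mathrm E_s)\text{ hold for all }s\in[S^{1/(5b)},S^{1-\theta/2}].\tag{9}$$

**Lemma 5.4.** *Under (9), $(\mathrm E_S)$ holds.*

*Proof.* Put $t_i=t-S^3+iS^{5/2}$ for $0\le i\le\sqrt S$. Consider the event that $B_{S^b}(x)\times[t_{i-1},t_i]$ is $S$-thin and $B_{S^b/2}(x)$ is not clean at time $t_i$. By Lemma 5.3 and a union bound, it is $\frac12$-rare on $[t_{i-1},t_i]$.

If the ball is clean at some $t_i$, Lemma 3.3 applies from that time on. The total probability is at most $2^{-\lfloor\sqrt S\rfloor}+\sqrt S\,e^{-S/10}\le e^{-S^{1/4}}$. ∎

**Lemma 5.5.** *Under (9), $(\mathrm C_S)$ holds.*

*Proof.* Put $L=S/10$, $m=S'$, $\hat m=L''$, $R=S\log^{-10}S$ and $\epsilon=\epsilon(S)$. Exclude:

1. the exceptional sets of Lemma 3.1 on $Q_S(z)$, for $m$ and for $\hat m$;
2. the exceptional set of Lemma 5.1 on $Q_{2L}(z)$;
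3. the event that the times $u\in[t-S^2,t]$ for which the event of Lemma 5.3 occurs at some $(y,u)$, $y\in\mathbb Z^d\cap B_S(x)$, have total measure greater than $S^{-d}$.

The third event is controlled by Fubini's theorem and Markov's inequality. The union is $S^{-2d-8}$-rare on $[t-2S^2,t]$.

Suppose there is nevertheless a contact $(w,\omega)$ at a point of $Q_1(z)$. Translate that point to $(0,0)$, and put $W=\omega w$.

*Step 1: changing the smoothing length.* By (6), the relations (3) hold on $Q_{0.7S}$ for both $m$ and $\hat m$, with error $S^{-1/4}$. Let
$$Y=K_m*\tilde\rho_{\hat m}-K_{\hat m}*\tilde\rho_m.$$
Since convolutions commute,
$$\partial_tY=j_m-j_{\hat m},\qquad\Delta Y=\rho_m-\rho_{\hat m}+O(S^{-1/4}).$$
So $\hat w=w-Y$, taken with smoothing length $\hat m$, satisfies $p_{\hat w}=p_w+O(S^{-1/4})$ and $q_{\hat w}=q_w$.

To bound $Y$, put $V=K_{S/5}*\tilde\rho_{\hat m}$. Then
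$$K_m*\tilde\rho_{\hat m}=K_m*g_{S/5}*\tilde\rho_{\hat m}-(g_m*V-V).$$
By Lemma 4.2, this is $O(m^2+S^{2-\alpha}m^\alpha)$ on $Q_L$. The other term of $Y$ is bounded in the same way. Thus $|Y|\le CS^{2-\alpha\theta}$ on $Q_L$.

*Step 2: $W$ is small somewhere in each small earlier cylinder.* In this step, measure space in units of $L$, and time and the functions $w,W,Y$ in units of $L^2$. This does not change $p$ or $q$.

Let $C_2$ be the supremum of the heat kernel over all times and all distances at least $1/4$. Choose $\kappa=\kappa(d)\le1/4$ so that the heat kernel from any point of $Z=Q_\kappa(0,-\kappa^2)$ to $(0,0)$ is at least $1+C_2$. Put $\eta=3A\theta\epsilon$ and $s_0=\epsilon^{1/(2d+4)}$. We claim that, for some $C_3=C_3(d)$,
$$\min_{Q_s(z_1)}W\le C_3\,\eta\,s^{-d}\qquad\text{whenever }Q_s(z_1)\subset Z\text{ and }s\ge s_0.\tag{10}$$

Let $f\ge0$ be a parabolic rescaling of a fixed smooth bump, supported in $Q_s(z_1)$ and of integral $1$. Let $\Phi$ be its heat potential, so that $(\partial_t-\Delta)\Phi=f$. By scaling,
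$$0\le3\Phi\le C_3s^{-d},\qquad|\Delta\Phi|+|\partial_t\Phi|\le Cs^{-d-2}.$$
Set $\psi=\eta\,(3\Phi-3C_2-2-t)$. On $Q_1$ we have $\psi\le-\eta$ when $t=-1$ or $|y|\ge1/2$, while $\psi(0,0)\ge\eta$.

Consider $w^*=\hat w-\omega\psi$. It is $L'$-admissible, because $\eta s^{-d-2}\le2\sqrt\epsilon$ and $r(L')-r(S)\ge c/\log S$. Since $|Y|\le\eta/2$, it satisfies the boundary condition of Lemma 5.1.

Suppose (10) fails. Then $\omega w^*\ge0$ on the support of $f$. Off that support,
$$\omega(p_{w^*}-q_{w^*})\ge\epsilon+\eta-CS^{-1/4}\ge\epsilon(L').$$
The last inequality holds because $\epsilon(L')/\epsilon\to(1-\theta)^{-A}\le1+2A\theta$ as $S\to\infty$. Lemma 5.1 now gives $\omega w^*(0,0)\ge-CL^{-\theta}$. But $\omega w^*(0,0)\le-\eta/2$. This contradiction proves (10).

*Step 3: the contradiction.* Take $s=s_0$ in (10) and use the Hölder estimate (1) for $W$. In the same units,
$$0\le W\le C\sqrt\epsilon+Cs_0^\alpha\le C\log^{-24}S\quad\text{on }Z.$$
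Return to the units used before Step 2, and put $z_1=(0,-\kappa^2L^2)$. By (4) and (6),
$$\rho_R\le r(S)+C\log^{-4}S\le r(R)\quad\text{on }Q_{\kappa L/2}(z_1).$$
Since $R\log^9R=o(L)$, exclusion 3 shows that the hypothesis of Lemma 4.3 holds on $Q_{\kappa L/4}(z_1)$. Hence
$$W\ge\frac{\epsilon\kappa^2L^2}{16(8d+4)}-C\quad\text{on }Q_{\kappa L/8}(z_1).$$
This contradicts (10) with $s=\kappa/8$, provided $\theta$ was chosen so that
$$3A\theta\,C_3(8/\kappa)^d\le\frac{\kappa^2}{32(8d+4)}.\tag{11}$$
None of $A,C_3,\kappa$ depends on $\theta$, so this choice is possible. ∎

## 6. Proof of Theorem 1

### Starting the induction

Consider the following statement, for all $(x,t)$.

- $(\mathrm B_R)$: The event that $B_{2R}(x)$ holds at most $R^{d+1}$ particles throughout $[t-R,t]$, and $B_R(x)$ is not clean at time $t$, is $e^{-R^{1/4}}$-rare on $[t-R,t]$.

**Lemma 6.1.** *If $S_0$ is large and $(\mathrm B_R)$ holds for all $R\in[S_0/10,S_0^{5b}]$, then $(\mathrm C_S)$ and $(\mathrm E_S)$ hold for all $S\ge S_0$.*

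*Proof.* First let $S\le S_0^{5b}$. Clearly $(\mathrm B_S)$ implies $(\mathrm E_S)$.

For $(\mathrm C_S)$, consider the times $u\in[t-S^2,t]$ for which the event of $(\mathrm B_{S/10})$ occurs at $(x,u)$. By Markov's inequality, they have measure at most $S^{-d}$ outside an $S^{-2d-8}$-rare set. Suppose there is then a contact at $z'\in Q_1(z)$. By (6), Lemma 4.3 applies on $Q_{S/20}(z')$ and gives $W(z')>0$, which is impossible.

For larger $S$, apply Lemmas 5.4 and 5.5 by induction on dyadic ranges of $S$. ∎

We now verify the hypothesis of Lemma 6.1. Write $n=\lfloor R^{d+1}\rfloor$.

**Cases (a) and (b).** Fix a large $S_0$. Let $\pi_n(\tau)$ be the supremum, over isolated systems of at most $n$ particles, of the probability that infection is present at time $\tau$. Apply Lemma 3.2 with $\ell=R$ and $\sigma=t-\tau$, where $\tau\le1$. Until they meet another particle, the inner particles evolve as an isolated system. So the probability in $(\mathrm B_R)$ is at most
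$$Cn^3\tau+\pi_n(\tau).$$
The range of $R$ is bounded. We may therefore choose $\tau$ small first, and it remains to show that $\pi_n(\tau)\to0$ for fixed $n$ and $\tau$.

In case (a), let $\lambda\to\infty$. With probability tending to $1$, all recovery clocks ring before time $\tau$ and before any jump clock or relevant infection clock.

In case (b), use the original time units. In one unit of time, with probability bounded below in terms of $n,d,D,\lambda$, the particles move to distinct sites, stop, and all recover. The available time is $\tau h^{-2}$, which tends to infinity as $\mu\to0$.

**Case (c).** Choose $\gamma\in(0,\lambda/4]$ with $2dD(e^\gamma-1)\le\lambda/2$. Put
$$\delta=e^{-\gamma(2R-1)},\qquad f(y)=(e^{-\gamma|y-x|}-\delta)_+,\qquad F=\sum_{i\text{ infected}}f(X_i).$$
Then $D\Delta_1f\le\frac\lambda2(f+\delta)$. While $B_{2R}(x)$ holds at most $n$ particles, $F$ has drift at most $-\frac\lambda2F+\frac\lambda2n\delta+\beta n^2$. So the conditional expectation of $F(t)$, restricted to the event that this particle bound holds throughout $[t-R,t]$, is at most
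$$ne^{-\lambda R/2}+n\delta+2\beta n^2/\lambda.$$
An infected particle in $B_R(x)$ forces $F\ge\frac12e^{-\gamma R}$ when $R$ is large in terms of $\gamma$. Markov's inequality gives $(\mathrm B_R)$ if we choose first $S_0$ large, depending on $\lambda$, and then $\beta$ small.

Thus in all three cases, $(\mathrm C_S)$ and $(\mathrm E_S)$ hold for all $S\ge S_0$. For the rest of this section, constants may depend on all parameters.

### The Poisson initial state

**Lemma 6.2.** *Let $T$ be large and $R=\sqrt T\log^{-10}T$. For each $x$, the region $B_{\sqrt T}(x)\times[0,T]$ is $R$-thin with probability at least $1-e^{-T^c}$.*

*Proof.* Put $L=\sqrt T\log^{12}T$ and $m=L''$.

We first bound particle numbers. The function $f(y)=\exp(-\sqrt{1+|y-y_0|^2/T})$ satisfies $|\Delta_hf|\le Cf/T$. No two particles jump simultaneously, so for a suitable $C'$,
$$\prod_i\big(1+e^{-C't/T}f(X_i(t))\big)$$
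is a supermartingale. Its initial mean is at most $\exp(CT^{d/2})$. By the maximal inequality and a covering argument, we may assume that every ball of radius $\sqrt T$ centred in $B_{3L}(x)$ holds at most $CT^{d/2}$ particles throughout $[0,T]$.

By Poisson concentration, and the net argument of Lemma 3.1, we may also assume that $|\rho_m(\cdot,0)-1|\le L^{-1/4}$ on $B_{2L}(x)$. Finally, exclude the exceptional sets of Lemmas 3.1 and 5.1 on $B_{2L}(x)\times[0,T]$. All excluded events have stretched-exponentially small probability.

Let $U=\int_0^tj_m\ge0$. Then $\Delta U=\rho_m-1+O(L^{-1/4})\ge-2$. The mean value inequality on balls of radius $\sqrt T$ gives $U\le CT$ on $B_L(x)\times[0,T]$. So $u=U-t$ satisfies
$$|u|\le C_1T,\qquad p_u=1+O(L^{-1/4}),\qquad q_u=1.$$
Put $\psi=4C_1|y-x|^2\log^{-24}T+t\log^{-23}T$. For either sign, $w=u+\omega\psi$ is $L'$-admissible and satisfies the boundary condition of Lemma 5.1. Moreover,
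$$\omega(p_w-q_w)\ge\tfrac12\log^{-23}T\ge\epsilon(L').$$
Hence $|u|\le CT\log^{-23}T$ on $B_{2\sqrt T}(x)\times[0,T]$. By (4), $\rho_R\le1+C\log^{-3}T\le r(R)$. ∎

### Conclusion

Let $t$ be large, and put $T=2t$ and $R=\sqrt T\log^{-10}T$. Then $R^2\log^{18}R\le t$ and $T\le R^3$. Except with probability $e^{-t^c}$:

- $B_{5R^b}(0)\times[0,T]$ is $R$-thin, by Lemma 6.2;
- $B_{4R^b}(0)$ is clean at time $t$, by Lemma 5.3;
- $B_R(0)$ is clean throughout $[t,2t]$, by Lemma 3.3.

Summing over $t,2t,4t,\dots$ proves the first assertion.

Now suppose the initial infection lies in $B_{R^b}(0)$. Apply Lemma 3.3 on $[0,t]$ at polynomially many points of the sphere of radius $2R^b$. Except with probability $e^{-t^c}$, the infection does not cross this sphere by time $t$. It is then extinct at time $t$. ∎

## 7. Proof of Theorem 2

This section is independent of Sections 3–6, and letters are reused. Let $d\ge2$ and let $L$ be a large integer. Unless stated otherwise, measure space in units of $L$ and time in units of $L^2$. Put $r=\sqrt d+2$.

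Let $\mathcal I_t$ be the union of the origin and all edges crossed by infected particles up to time $t$. It is compact and connected, and contains every site that has held an infected particle by then. Define
$$T(x)=\min_{t\ge0}\big(t+20\operatorname{dist}(x,\mathcal I_t)\big),\qquad x\in\mathbb R^d.$$
Then $T$ is $20$-Lipschitz and $T\ge T(0)=0$. Every $x$ is joined to $0$ by a path on which $T\le T(x)$: go straight to the minimising point of $\mathcal I_t$, and then travel inside $\mathcal I_t$.

### A deterministic cascade

Put $s_0=\ell_0=1$ and
$$R_k=500r\ell_k,\qquad s_{k+1}=2^{k+9}R_k,\qquad\ell_{k+1}=2^{k+7}s_{k+1}.$$
Put also $u_k=4-2^{-k}$ and $U_k=19+2^{-k}$. Call $x$

- *$k$-fast* if $\max_{B_{s_k}(x)}T\le T(x)+u_ks_k$;
- *$k$-steep* if $\min_{B_{\ell_k}(x)}T\le T(x)-U_k\ell_k$;
- *$k$-bad* if it is neither.

If the infection dies out, then $T(x)\ge20|x|-O(1)$. In that case the origin is $k$-bad for all large $k$.

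**Lemma 7.1.** *Suppose $B_{R_k}(0)$ contains no $k$-bad point. If $x$ is $(k+1)$-bad, then $B=B_{\ell_{k+1}}(x)$ contains two $k$-bad points at distance more than $R_k/10$.*

*Proof.* Write $R=R_k$, and suppose there are no two such points. If $B$ contains a $k$-bad point $x_*$, let $O$ be the open ball of radius $R$ around it. Then $0\notin\overline O$, and all $k$-bad points of $B$ lie in $B_{R/10}(x_*)$. Otherwise let $O=\emptyset$. We show that $x$, which is not $(k+1)$-steep, must be $(k+1)$-fast.

Fix $z\in B_{s_{k+1}}(x)\setminus O$. Put $u=(u_k+u_{k+1})/2$ and $U=(U_k+U_{k+1})/2$. Charge a path $u$ per unit length on $\partial O$ and on the part of the segment $[x,z]$ outside $O$. Charge $U$ elsewhere. Let $\psi(y)$ be the infimal cost of a path from $y$ to $z$. Then $\psi$ is $U$-Lipschitz, and
$$\psi(x)\le us_{k+1}+40R.$$
Let $y$ minimise $T+\psi$ over $B$.

*The point $y$ is more than $3R$ from $\partial B$.* Otherwise, tracking the distance from $x$ along paths gives $\psi(y)\ge U(\ell_{k+1}-s_{k+1}-5R)$. Since $x$ is not $(k+1)$-steep,
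$$(T+\psi)(y)-(T+\psi)(x)\ge2^{-k-2}\ell_{k+1}-24s_{k+1}-140R>0.$$

*The point $y$ is not $k$-bad.* Otherwise $y\in B_{R/10}(x_*)$ and $\overline O\subset B$. Then $\psi(y)\ge\min_{\partial O}\psi+17R$. Since $d\ge2$, travelling along the sphere gives $\max_{\partial O}\psi\le\min_{\partial O}\psi+4\pi R$. The path from $y$ to $0$ on which $T\le T(y)$ therefore meets $\partial O$ at a point with a smaller value of $T+\psi$.

The point $y$ is not $k$-steep either, because $\psi$ is $U$-Lipschitz and $U<U_k$. So $y$ is $k$-fast. If $|y-z|\ge s_k$, a nearly optimal path gives $y'$ with $|y'-y|=s_k$ and $\psi(y')<\psi(y)-u_ks_k$, which contradicts minimality. Hence $|y-z|<s_k$, and
$$T(z)\le T(y)+20s_k\le T(x)+us_{k+1}+60R.$$
Any point of $B_{s_{k+1}}(x)\cap O$ is within $2R$ of such a $z$. Therefore
$$T\le T(x)+us_{k+1}+100R\le T(x)+u_{k+1}s_{k+1}\quad\text{on }B_{s_{k+1}}(x).\qquad∎$$

### Faults are unlikely

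For $v\in\mathbb Z^d$, let $\tau(v)$ be the first time an infected particle lies in $B_r(v)$. Call a cell $(v,n)\in\mathbb Z^d\times\mathbb Z_{\ge0}$ *faulty* if
$$\tau(v)\in[n,n+1),\qquad|\tau(v)-T(v)|\le20r,\qquad\max_{B_r(v)}T>\tau(v)+3.$$

If $x$ is $0$-bad and $v$ is a nearest point of $\mathbb Z^d$, then $(v,\lfloor\tau(v)\rfloor)$ is faulty. Indeed, since $x$ is not $0$-steep, the minimising point in the definition of $T(x)$ is within distance $1$ of $x$. So $\tau(v)\le T(x)\le T(v)+20r$. The inequality $T(v)\le\tau(v)+20r$ always holds. The last condition holds because $x$ is not $0$-fast.

**Lemma 7.2.** *Let $\varepsilon>0$. If $\lambda$ is small enough, or if $\mu$ is large enough, then for a suitable $L$ the following holds. Any $M$ cells whose centres are at mutual distances at least $40r$ are all faulty with probability at most $\varepsilon^M$.*

*Proof.* The *free path* of a particle is the path obtained by obeying all its healthy jump clocks. The particle follows it until it is first infected. Apart from the extra particle, the free paths, marked with the infection clocks, form a Poisson process.

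A *stack* is an independent copy of one particle's infected jump clocks and recovery clock. We may choose a particle at a stopping time and let it use a new stack, in place of its own clocks, until a later stopping time. Provided no particle uses two stacks at once, the strong Markov property shows that the joint law of the process and the marked free paths is unchanged. Below, a stack attached to $v$ is used for one unit of time or until the particle leaves $B_{17r}(v)$, whichever comes first. Different cells therefore never conflict.

Fix an integer $N$. A faulty cell has *type B* if, by time $\tau(v)+1$, at least $N$ distinct particles have been in $B_{7r}(v)$ while infected. Otherwise it has *type A*. We show that, for any $\varepsilon_1>0$, we can arrange that $k$ separated cells all have a given type with probability at most $\varepsilon_1^k$. Since at least half of the $M$ cells share a type, the probability in the lemma is then at most $(4\sqrt{\varepsilon_1})^M$. We use a separate construction for each type.

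*Type B.* Give a stack to each of the first $N$ particles to be in $B_{7r}(v)$ while infected. Call a stack successful if, during one unit of time, it has no recovery ring, and its walk stays in $B_{9r}(0)$ and passes within $1/20$ of every point of $B_{8r}(0)$. By Donsker's theorem, this has probability at least $c_0e^{-\lambda L^2}$ for $L\ge L_0$, where $c_0>0$ and $L_0$ depend only on $d$ and $D$.

At a cell of type B, a successful stack would give $T\le\tau(v)+3$ on $B_r(v)$. So all its stacks fail. The required bound holds once
$$(1-c_0e^{-\lambda L^2})^N\le\varepsilon_1.\tag{12}$$

*Type A.* Let $\Gamma(v,n)$ be the set of free paths satisfying
$$|X(t)-v|\le3r+(n-t)_+/40\qquad\text{for all }0\le t\le n+2.$$
We need two facts about these sets.

First, suppose $(v,n)$ is faulty, and a particle with free path in $\Gamma(v,n)$ is first infected at $(y,t)$, with $t\le n+2$. Then $n\le T(v)+20r\le t+20|y-v|+20r$. With the definition of $\Gamma$, this gives $|y-v|\le7r$.

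Second, two faulty cells satisfy $|n-n'|\le20|v-v'|+60r$. If a path belongs to both of their sets $\Gamma$, evaluating it at time $\min(n,n')$ gives $|v-v'|\le15r$. So for separated cells that can all be faulty, the sets $\Gamma$ are disjoint. They therefore carry independent Poisson processes.

Give a stack to a particle that realises $\tau(v)$, and call it the seed. We now use the original units. Take integers $1/\delta\ge1$ and $1\le J\le\lceil L^{1/4}\rceil$, and put $t_i=iL$ for $0\le i<J$. Let $\gamma$ be the walk of the stack. Call the stack *nice* if:

- up to time $t_{J-1}+2\delta$, it has no recovery ring and $|\gamma|\le L$;
- $\gamma$ is constant on $[t_i,t_i+2\delta]$ for at least a fraction $\frac12e^{-4dD}$ of the indices $i$.

Fix a nice stack, a site $y\in LB_r(v)$, and a time $s\in\delta\mathbb Z\cap[nL^2,(n+1)L^2]$. For each index counted in the second condition, let $A_i$ be the set of marked paths in $\Gamma(v,n)$ that jump exactly once during $[s+t_i,s+t_i+\delta]$, landing at $y+\gamma(t_i)$. Under (R), require also that infection clock $1$ rings later in that interval.

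The intensity of $A_i$ is at least $c\mu$, where $c>0$ depends on $\delta$, $d$ and $\beta$ but not on $L,n,\mu,\lambda$. Indeed, by reversibility, the parts of the path before and after this interval are independent random walks. By Donsker's theorem, they stay within distance $L$ of their starting points for any fixed multiple of $L^2$ with probability bounded below. If the multiple is large, Doob's inequality on dyadic time intervals shows that the backward walk then stays in the widening cone with probability at least $1/2$.

For $i\ne i'$, the intensity of $A_i\cap A_{i'}$ is at most $C\mu L^{-d/2}$. So $\bigcup_iA_i$ has intensity at least $c'\mu J$, if either $J=1$ or $L$ is large.

Now take $y$ to be the seed's position at its selection time, and $s$ that time rounded up to $\delta\mathbb Z$. Every particle of $\bigcup_iA_i$ is infected no later than $L^2$ after the selection time. It is either infected before its meeting with the seed is due, or it follows its free path and is infected at that meeting. By the first fact, type A then forces $\bigcup_iA_i$ to contain fewer than $N$ particles.

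So type A implies that the stack is not nice, or that this count is less than $N$ for some pair $(y,s)$. These events are independent for different cells. Each has probability at most
$$\mathbb P(\text{the stack is not nice})+C\delta^{-1}L^{d+2}\,\mathbb P\big(\mathrm{Poisson}(c'\mu J)<N\big).\tag{13}$$

It remains to satisfy (12) and make (13) at most $\varepsilon_1$.

- *Small $\lambda$.* Choose $N$ with $(1-c_0/2)^N\le\varepsilon_1$. Take $\delta=1$ and $J=\lceil L^{1/4}\rceil$. Choose $L$ large, and then $\lambda$ small.
- *Large $\mu$.* Fix a large $L\ge L_0$ and take $J=1$. Choose $N$ to satisfy (12), then $\delta$ small, and then $\mu$ large. ∎

### Conclusion

Suppose the infection dies out. Let $k$ be the least integer such that $B_{R_k}(0)$ contains a $k$-bad point. Repeated use of Lemma 7.1 gives a binary tree rooted at that point, with $2^k$ leaves that are $0$-bad.

The leaves below a node of level $i$ lie within $2\ell_i$ of it, and sibling nodes of level $i$ are more than $50r\ell_i$ apart. The leaves therefore give $2^k$ faulty cells with centres at mutual distances at least $40r$.

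Label each node $x$ by its nearest lattice point and by $\lfloor T(x)\rfloor$. Given its parent's label, a node of level $i$ has at most $(C\ell_{i+1})^{d+1}$ possible labels. The same bound holds for the root. Each leaf label leaves at most $C$ choices for its cell. Since $\log\ell_i=O(i^2)$, the number of possible families of cells is at most
$$C^{2^k}\prod_{i=0}^k(C\ell_{i+1})^{(d+1)2^{k-i}}\le C_d^{\,2^k},$$
where $C_d$ depends only on $d$. By Lemma 7.2, the extinction probability is at most $\sum_{k\ge0}(C_d\varepsilon)^{2^k}$. This tends to $0$ with $\varepsilon$. ∎
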